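# Simplicity without uniqueness: simple twisted group C\*-algebras with many traces and without comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated solvable group $G$ and a $\{\pm1\}$-valued 2-cocycle $\sigma$ such that $C^*_r(G,\sigma)$ is simple, has continuum many extreme traces, and fails strict comparison. It follows that a simple reduced crossed product can have many equivariant pseudo-expectations, which answers a question recorded by Geffen and Ursu. The group has derived length three, and this is optimal. We also show that one C\*-simple isotropy group does not force a minimal étale groupoid to have a simple reduced C\*-algebra.

## 1. Introduction

Crytser and Nagy [CN] looked for a common mechanism behind the simplicity theorems for groupoid C\*-algebras and crossed products. Earlier arguments used states that extend *uniquely* from a subalgebra. They replaced uniqueness by a *faithfulness* condition on all extensions [CN, Cor. 3.4]. They deduced that a minimal Hausdorff étale groupoid has a simple reduced C\*-algebra if its interior isotropy group is C\*-simple at some unit "of continuous reduction" [CN, Thm. 7.7].

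### Previously known results

In the untwisted setting, simplicity has turned out to force uniqueness.

* A C\*-simple group has a unique trace (Breuillard–Kalantar–Kennedy–Ozawa [BKKO]). It even has Powers' averaging property (Haagerup [H], Kennedy [K]).
* For minimal Hausdorff étale groupoids with compact unit space, simplicity is equivalent to uniqueness of the equivariant pseudo-expectation (Kennedy–Kim–Li–Raum–Ursu [KKLRU]).
* In the second countable case it is also equivalent to C\*-simplicity of the generic isotropy group. This is due to Bray–Kennedy [BrK] and Boldrini for group actions, following Hartman–Kalantar [HK], and to Boldrini [Bo] for groupoids.

With a twist, or with noncommutative coefficients, three basic questions have to my knowledge remained open.

**Question 1.** *If $C^*_r(G,\sigma)$ is simple, does it have a unique trace?*

Bédos and Omland studied the two properties systematically [BO1, BO2] and proved them equivalent for FC-hypercentral groups. Both properties hold when $G$ is C\*-simple (Bryder–Kennedy [BK]).

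**Question 2.** *If $\mathcal B$ is unital and $\mathcal B\rtimes_rG$ is simple, is the equivariant pseudo-expectation unique?*

An equivariant pseudo-expectation is an equivariant unital completely positive map from $\mathcal B\rtimes_rG$ to the $G$-injective envelope of $\mathcal B$ that is the identity on $\mathcal B$. For $G$-simple $\mathcal B$, Kennedy and Schafhauser [KS] proved that simplicity is equivalent to faithfulness of all such maps. Geffen and Ursu [GU, §3] describe the gap between faithfulness and uniqueness as one of the obstructions to a general simplicity criterion. Uniqueness has recently been identified with a generalized Powers averaging property [PA].

**Question 3.** *Does every simple $C^*_r(G,\sigma)$ have strict comparison?*

This is a twisted counterpart of [STW, Problem XCI]. The answer is yes for virtually polycyclic groups (Eckhardt–Wu [EW]; see also [EV]) and for large classes of nonamenable groups [RTV, FKOP]. For amenable groups with a unique trace, see [SA].

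### New results

All three questions have negative answers. Throughout, "trace" means tracial state. For amenable $G$ the full and reduced twisted algebras coincide, and we write $C^*(G,\sigma)$.

**Theorem A.** *Let $k\ge2$. There are a quotient $G$ of $\mathbb Z^{2k}\wr(\mathbb Z\wr\mathbb Z)$ and a 2-cocycle $\sigma:G\times G\to\{\pm1\}$ such that $\mathcal A=C^*(G,\sigma)$ has the following properties.*

1. *$\mathcal A$ is simple.*
2. *$\mathcal A$ has continuum many extreme traces.*
3. *Some projection $q$ in a matrix algebra over $\mathcal A$ satisfies $\tau(q)=k$ for every trace $\tau$, while $[q]-[1]\notin K_0(\mathcal A)_+$. Moreover, $K_0(\mathcal A)$ is not weakly unperforated.*

*In particular, $\mathcal A$ fails strict comparison, is not $\mathcal Z$-stable, and has infinite nuclear dimension.*

**Corollary B.** *There is an action of a finitely generated solvable group $G$ on a simple, separable, unital, nuclear C\*-algebra $\mathcal B$ such that $\mathcal B\rtimes_rG$ is simple and has continuum many $G$-equivariant conditional expectations onto $\mathcal B$.*

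Thus faithfulness cannot be replaced by uniqueness in the Kennedy–Schafhauser criterion. The next theorem shows where the phenomenon begins among solvable groups.

**Theorem C.**

1. *If $G$ is finitely generated and metabelian, then for every $\sigma$ the algebra $C^*(G,\sigma)$ is simple if and only if it has a unique trace.*
2. *There are a countable, locally finite, metabelian 2-group $G$ and a $\{\pm1\}$-valued cocycle $\sigma$ such that $C^*(G,\sigma)$ is a simple AF algebra whose trace simplex is the Poulsen simplex.*

Finally, Boldrini [Bo] leaves open whether a single C\*-simple isotropy group forces simplicity. It does not, and the continuous reduction hypothesis in [CN, Thm. 7.7] cannot be removed.

**Theorem D.** *There is a minimal, second countable, Hausdorff étale groupoid $\mathcal G$, with Cantor unit space and open isotropy, such that some isotropy group is C\*-simple but $C^*_r(\mathcal G)$ is not simple.*

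These results do not decide strict comparison for untwisted C\*-simple groups, or for twisted group algebras with a unique trace.

### Method

We construct minimal *affine* actions on compact abelian groups. The Chern class obstruction is Villadsen's [V], and its use for subshifts with many free coordinates is due to Giol and Kerr [GK]. Joseph [J] used wreath products to build minimal actions that are topologically free but not essentially free.

The new difficulty is that our subshift must be a coset of a subgroup, so every affine combination of its points must also have a dense orbit. We achieve this with parity constraints. They force an odd coefficient to occur in every point, and one odd coefficient suffices to move that point approximately anywhere.

## 2. Affine actions and cocycles

We use the following standard theorem [AS]: if a countable amenable group $\Lambda$ acts minimally and topologically freely on a compact metrizable space $X$, then $C(X)\rtimes\Lambda$ is simple.

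**Lemma 2.1.** *Let a countable amenable group $\Lambda$ act by automorphisms on a compact metrizable abelian group $L$. Let $K\le L$ be a closed invariant subgroup of index two, and put $X=L\setminus K$. Then*
$$C(X)\rtimes\Lambda\cong C^*(\widehat K\rtimes\Lambda,\sigma)$$
*for some $\{\pm1\}$-valued cocycle $\sigma$.*

*Proof.* Let $z\in\widehat L$ be the character with kernel $K$. It is a central involution of $\widetilde G=\widehat L\rtimes\Lambda$, and $\widetilde G/\langle z\rangle=\widehat K\rtimes\Lambda$. A normalized section of this central extension defines $\sigma$. Representations of $\widetilde G$ with $z\mapsto-1$ correspond to $\sigma$-representations of the quotient. Hence
$$C^*(\widehat K\rtimes\Lambda,\sigma)\cong\tfrac{1-z}2\,C^*(\widetilde G).$$
Under the Fourier isomorphism $C^*(\widetilde G)\cong C(L)\rtimes\Lambda$, the central projection $\frac{1-z}2$ becomes $1_X$. ∎

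## 3. A minimal affine action of $\mathbb Z\wr\mathbb Z$

### 3.1. Notation

Fix $k\ge2$. Let $N=\bigoplus_{p\in\mathbb Z}\mathbb Ze_p$, with shift $Se_p=e_{p+1}$. Let
$$\Lambda=N\rtimes\langle t\rangle=\mathbb Z\wr\mathbb Z,\qquad tat^{-1}=Sa.$$
We identify $at^i\in\Lambda$ with $(a,i)\in N\times\mathbb Z$.

Put $T=(\mathbb R/\mathbb Z)^{2k}$ and $\Omega=T^\Lambda$. The left shift action of $\Lambda$ on the compact group $\Omega$ is given by
$$(b\cdot x)(a,i)=x(a-b,i)\quad(b\in N),\qquad (tx)(a,i)=x(S^{-1}a,i-1).$$
It makes $\Omega$ a module over $\mathbb Z[\Lambda]$.

The *support* of $x$ is $\{i\in\mathbb Z:x(\cdot,i)\neq0\}$. The group $N$ preserves supports, and $t$ shifts them by one. For a subgroup $M\le N$ and a set $J\subset\mathbb Z$, put
$$E(M,J)=\{x\in\Omega: x\text{ is fixed by }M\text{ and supported in }J\}.$$
This is a closed $N$-invariant subgroup, and $t^iE(M,J)=E(S^iM,J+i)$.

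Fix a compatible metric on $\Omega$ that is invariant under addition, and let $\|x\|$ be the distance from $x$ to $0$. Put
$$N_R=\bigoplus_{|p|\le R}\mathbb Ze_p,\qquad F_R=N_R\times[-R,R].$$
The sets $F_R$ exhaust $\Lambda$. The left translates of $F_R$ are the *$R$-windows*
$$(a_0+S^iN_R)\times[i-R,i+R].\tag{1}$$

For $Q$ a power of two, let $N(Q)$ be the kernel of the map $N\to(\mathbb Z/Q)^{\mathbb Z/Q}$ that reduces indices and coefficients modulo $Q$. It is $S$-invariant, and $N/N(Q)$ is a finite 2-group on which $S^Q$ acts trivially. If $Q\mid Q'$, then $N(Q')\subset N(Q)$.

**Definition 3.1.** A closed $\Lambda$-invariant set $X\subset\Omega$ is a *model* if there are a closed subgroup $K\le\Omega$, a point $y$, a power of two $Q$, a subgroup $M$ with $N(Q)\le M\le N$, and a $Q$-periodic set $J\subset\mathbb Z$, such that:

* **(M1)** $X=y+K$, $2y\in K$, and $N(Q)$ fixes $X$ pointwise.
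* **(M2)** The elements of $K$ with finite support and 2-power order are dense in $K$.
* **(M3)** The point $y$ is fixed by $M$ and by $t^Q$, we have $E(M,J)\subset K$, and $J$ has density greater than $1-1/k$.

The group $K=X-X$ is then $\Lambda$-invariant and fixed pointwise by $N(Q)$. Models exist: take $X=K=E(N,\mathbb Z)$, $y=0$, $Q=1$, $M=N$ and $J=\mathbb Z$.

### 3.2. The perturbation

**Proposition 3.2.** *Let $X$ be a model, $\varepsilon>0$, and $1\ne g_0\in\Lambda$. There is a model $X'$ such that:*

* *(a) the Hausdorff distance between $X$ and $X'$ is at most $\varepsilon$;*
* *(b) for all $z,z'\in X'$ there is $g\in\Lambda$ with $\|gz-z'\|<2\varepsilon$;*
* *(c) the points moved by $g_0$ are dense in $X'$.*

*Proof.* Let $K,y,Q,M,J$ be as in Definition 3.1.

**Step 0: constants.** Choose $R\ge1$ such that $\|x\|<\varepsilon$ whenever $x$ vanishes on $F_R$.

By (M2) and compactness, finitely many finitely supported elements of 2-power order come within distance less than $\varepsilon$ of every point of $K$. Their $N$-orbits are finite by (M1). These orbits generate a finite $N$-invariant 2-group $W\le K$. Choose $r\ge R$ such that every element of $W$ is supported in $[-r,r]$.

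Choose a power of two $P>10r$, divisible by $Q$, so large that
$$J'=J\setminus(P\mathbb Z+[-5r,5r])$$
still has density greater than $1-1/k$. If $g_0=\sum a_pe_p$ lies in $N$, require also that $|a_p|<P$ for all $p$, and that $a_p=0$ for $|p|\ge P/2$. Put
$$Q'=2P^2|W|,\qquad\Delta=P\mathbb Z+[-3r,3r].$$

Define $\pi:N\to N$ by $\pi e_p=e_p$ for $p\in\Delta$ and $\pi e_p=0$ otherwise. Since $\Delta$ is $P$-periodic, $\pi$ commutes with $S^P$ and maps each of $N(P)$ and $N(Q')$ into itself.

Let $K^+$ be the set of $x\in\Omega$ that agree on each $R$-window with some element of $K$. It is a closed $\Lambda$-invariant subgroup containing $K$. Everything we add to $X$ will lie in $K^+$.

**Step 1: configurations that produce translations.** For $w\in W$, put $\bar w(a,i)=w(\pi a,i)$. Then $\bar w=w$ on $F_R$, and
$$b\cdot\bar w=\overline{(\pi b)\cdot w}\qquad(b\in N).$$
So $V=\{\bar w:w\in W\}$ is a finite $N$-invariant 2-group. It is fixed pointwise by every $b$ with $\pi b\in N(Q)$, and in particular by $N(P)$.

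Choose an injection
$$\ell:\{0,\dots,P-1\}\times V\to\{1,\dots,P|W|\}.$$
For $0\le j<P$, define a homomorphism $h_j:N\to V$ by
$$h_j(e_p)=\begin{cases}v&\text{if }p\equiv\ell(j,v)P\pmod{Q'}\text{ for some }v\in V,\\0&\text{otherwise.}\end{cases}$$
Then $h_j(e_p)=0$ unless $p\in P\mathbb Z\setminus\{0\}$. Also $h_j\pi=h_j$, and $h_j$ vanishes on $N(Q')$. Define $f_j\in\Omega$ by
$$f_j(a,i)=\big(h_j(a)\big)(a,i).$$
These configurations have three properties.

* **(F1)** $f_j$ is supported in $[-r,r]$, $Q'f_j=0$, and $b\cdot f_j=f_j$ whenever $\pi b\in N(Q')$.
* **(F2)** $b\cdot f_j-f_j=-h_j(b)$ for $b\in N(P)$.
* **(F3)** $f_j\in K^+$.

Indeed, if $b$ fixes $V$ pointwise, then
$$(b\cdot f_j)(a,i)=h_j(a-b)(a-b,i)=h_j(a-b)(a,i)=f_j(a,i)-h_j(b)(a,i).$$
This gives (F2) and the last part of (F1). The rest of (F1) is immediate.

For (F3), consider the window (1). If $|i|>2r$, then $f_j$ vanishes on it. Otherwise $S^iN_R\subset N_{3r}$, and on $N_{3r}$ we have $\pi=\mathrm{id}$ and $h_j=0$. Write $h_j(a_0)=\bar w$. For $a\in S^iN_R$ we get
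$$f_j(a_0+a,l)=w(\pi a_0+a,l).$$
So $f_j$ agrees on the window with the translate of $w$ by the element $a_0-\pi a_0$ of $N$. This translate lies in $K$.

**Step 2: new free coordinates.** Put
$$M'=\{a\in M:\pi a\in N(Q')\},\qquad E'=E(M',J'),\qquad D=\sum_{i=0}^{Q'-1}t^iE'.$$
We have $N(Q')\le M'$, so $t^{Q'}E'=E'$. Thus $D$ is a compact $\Lambda$-invariant group, fixed pointwise by $N(Q')$.

We claim that $D\subset K^+$. It suffices to treat $x\in E'$. Consider the window (1). If $[i-R,i+R]$ misses $J'$, then $x$ vanishes on the window.

Otherwise $[i-R,i+R]$ misses $\Delta$. Then $\pi$ vanishes on $S^iN_R$, so $M\cap S^iN_R\subset M'$. Hence two points of $a_0+S^iN_R$ that are congruent modulo $M$ are congruent modulo $M'$. The restriction of $x$ to the window therefore extends to an element of $E(M,J)\subset K$. This proves the claim.

**Step 3: parity constraints.** Let $\operatorname{aug}:\mathbb Z[N]\to\mathbb Z$ be the sum of the coefficients. For $\delta\in\{0,1\}$, let $U_\delta$ be the set of all sums
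$$\sum_{n\in\mathbb Z}\sum_{j=0}^{P-1}m_{n,j}\,t^nf_j,\qquad m_{n,j}\in\mathbb Z[N],\tag{2}$$
whose coefficients satisfy
$$\sum_{j=0}^{P-1}\operatorname{aug}(m_{i+j,j})\equiv\delta\pmod2\qquad\text{for every }i\in\mathbb Z.\tag{3}$$

By (F1), the sum (2) is finite at each coordinate. The coefficients enter (2) and (3) only through the finite ring $(\mathbb Z/Q')[N/N(Q')]$, so $U_0$ and $U_1$ are compact. Both are $\Lambda$-invariant and fixed pointwise by $N(Q')$. The set $U_0$ is a group, and $U_1$ is a coset of it with $U_1+U_1\subset U_0$. By (F3), both lie in $K^+$.

The element $f=\sum_{n\in P\mathbb Z}\sum_jt^nf_j$ lies in $U_1$, because for each $i$ exactly one $j$ has $i+j\in P\mathbb Z$. Define
$$K'=K+D+U_0,\qquad y'=y+f,\qquad X'=y'+K'=X+D+U_1.$$

We check that $X'$ is a model with data $K',y',Q',M',J'$.

* (M1) follows from the properties of $D$ and $U_\delta$ just listed.
* (M2) holds for each summand of $K'$. Each $t^iE'$ is a product of finite-dimensional tori indexed by $J'+i$. For $U_0$, each coefficient occurs in exactly one constraint (3). Keeping only the coefficients from finitely many constraints therefore gives finitely supported approximations in $U_0$, and these are killed by $Q'$.
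* For (M3), clearly $t^{Q'}$ fixes $y'$, and $E'\subset K'$. Let $b\in M'$ and $n\in P\mathbb Z$. Then $\pi S^{-n}b=S^{-n}\pi b\in N(Q')$, so $b$ fixes $t^nf_j$ by (F1). As $b\in M$ also fixes $y$, it fixes $y'$.

Since $K\subset K'\subset K^+$ and $y'-y\in K^+$, the sets $X$ and $X'$ have the same restrictions to $F_R$. This proves (a).

**Step 4: proof of (b).** Write $z\in X'$ as
$$z=x+\sum_{i=0}^{Q'-1}d_i+\sum_{n,j}m_{n,j}t^nf_j,\qquad x\in X,\quad d_i\in t^iE',$$
where (3) holds with $\delta=1$. Some coefficient has odd augmentation. After applying a power of $t$ to $z$, we may assume that it is $m=m_{0,j_0}$.

Given $v\in V$, put $b=e_0-e_{\ell(j_0,v)P}\in N(P)$. We claim that
$$b\cdot z-z=mv\quad\text{on }F_R.\tag{4}$$
We treat each summand of $z$.

* The element $b\in N(Q)$ fixes $x$.
* If $i\in\Delta$, then $J'+i$ misses $[-2r,2r]$. So $d_i$ and $b\cdot d_i$ both vanish on $F_R$.
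* If $i\notin\Delta$, then $\pi S^{-i}b=0$ and $S^{-i}b\in N(P)\subset M$. So $b\in S^iM'$, and $b$ fixes $d_i$.
* By (F2), applying $b$ changes $m_{n,j}t^nf_j$ by $-m_{n,j}t^nh_j(S^{-n}b)$. This is zero if $n\notin P\mathbb Z$. If $n\in P\mathbb Z\setminus\{0\}$, it is supported in $n+[-r,r]$ and so vanishes on $F_R$. If $n=0$, it equals $mv$ for $j=j_0$ and is zero for $j\ne j_0$.

This proves (4).

The action of $\mathbb Z[N]$ on $V$ factors through $(\mathbb Z/Q')[N/N(P)]$. This is the group ring of a finite abelian 2-group over $\mathbb Z/Q'$. It is a local ring, and its units are the elements of odd augmentation. Hence $mV=V$. So for every $w\in W$, some point in the orbit of $z$ agrees with $z+w$ on $F_R$.

Now let $z'\in X'$. The difference $z'-z\in K^+$ agrees on $F_R$ with some $\kappa\in K$. Choose $w\in W$ with $\|w-\kappa\|<\varepsilon$, and then $g$ with $gz=z+w$ on $F_R$. Then $gz-z'=w-\kappa$ on $F_R$, so $\|gz-z'\|<2\varepsilon$.

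**Step 5: proof of (c).** If $g_0\notin N$, put $i=0$. If $g_0=\sum a_pe_p\in N$, choose $i$ with $a_i\neq0$. In the second case, the coefficients of $\pi S^{-i}g_0$ at indices in $Q'\mathbb Z$ sum to $a_i\not\equiv0\pmod{Q'}$, so $g_0\notin S^iM'$.

Fix $0\ne c\in T$. For $l\in J'+i$, let $\kappa_l$ equal $c$ on $S^iM'\times\{l\}$ and $0$ elsewhere. Then $\kappa_l\in t^iE'\subset K'$, and $\kappa_l\to0$ as $l\to\infty$. In both cases $g_0\kappa_l\neq\kappa_l$. So if $g_0$ fixes $z\in X'$, it moves the points $z+\kappa_l\in X'$, which converge to $z$. ∎

### 3.3. The limit

Let $\mathfrak M$ be the closure of the set of models in the space of nonempty closed subsets of $\Omega$, with the Hausdorff metric. It is a nonempty compact metric space, and its members are $\Lambda$-invariant.

**Proposition 3.3.** *Some $X\in\mathfrak M$ is minimal and topologically free. For any such $X$, the algebra $C(X)\rtimes\Lambda$ is simple and isomorphic to $C^*(G,\sigma)$, where $G$ is a quotient of $\mathbb Z^{2k}\wr\Lambda$ and $\sigma$ takes values in $\{\pm1\}$.*

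*Proof.* For $n\ge1$ and $g_0\ne1$, consider two conditions on $Z\in\mathfrak M$:

* for all $z,z'\in Z$ there is $g\in\Lambda$ with $\|gz-z'\|<1/n$;
* the open $1/n$-balls centred at the points of $Z$ moved by $g_0$ cover $Z$.

The first condition is open, since it says that $Z\times Z$ lies in a fixed open set. The second is also open. Indeed, finitely many such balls of slightly smaller radius already cover $Z$, and all points close to their centres are moved by $g_0$.

Both conditions are dense by Proposition 3.2. By Baire's theorem, some $X\in\mathfrak M$ satisfies all of them. This $X$ is minimal and topologically free.

The inclusions $X-X+X\subset X$ and $X+X+X\subset X$ hold for models and pass to Hausdorff limits. So $X=y+K$, where $K=X-X$ is a closed invariant subgroup and $2y\in K$. A minimal topologically free $\Lambda$-space has no fixed point, so $0\notin X$. Thus $K$ has index two in the group $L=K\cup X$, and Lemma 2.1 applies.

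Finally, $\widehat K$ is a quotient of the $\Lambda$-module $\widehat\Omega=\bigoplus_\Lambda\mathbb Z^{2k}$. So $G=\widehat K\rtimes\Lambda$ is a quotient of $\mathbb Z^{2k}\wr\Lambda$. ∎

## 4. Proofs of Theorem A and Corollary B

Fix $X$ as in Proposition 3.3, and fix models $X_n\to X$. Put $\mathcal A=C(X)\rtimes\Lambda$. Part 1 of Theorem A is already proved.

### Periodic points of a model

Consider a model $X_n$ with data $K,y,Q,M,J$. The subgroup $H=M\rtimes\langle t^Q\rangle$ has finite index $s$ in $\Lambda$. The set $N\times J$ is a union of $s'$ right cosets of $H$, where $s'/s$ is the density of $J$. Thus
$$ks'>(k-1)s.\tag{5}$$

Let $Y$ be the set of $H$-fixed points of $\Omega$ that agree with $y$ outside $N\times J$. By (M3), $Y\subset y+E(M,J)\subset X_n$. The values on the $s'$ cosets identify $Y$ with $T^{s'}$.

For $x\in Y$ we have $(gx)(0,0)=x(g^{-1})$. So as $gH$ runs over $\Lambda/H$, the functions $x\mapsto(gx)(0,0)$ are the $s'$ coordinate projections $Y\to T$, together with $s-s'$ constant functions.

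### Traces

For $c\in T$, let $\Omega_c=\{x\in\Omega:x(0,0)=c\}$. These closed sets are pairwise disjoint.

Take $x=(c,\dots,c)\in Y$. The uniform measure on its finite orbit is an invariant probability measure on $X_n$. It gives $\Omega_c$ mass at least $s'/s>1/2$. A weak\* cluster point of these measures, as $n\to\infty$, is an invariant probability measure on $X$. Since $\Omega_c$ is closed, it gives $\Omega_c$ mass at least $1/2$.

By ergodic decomposition, some ergodic measure on $X$ gives $\Omega_c$ mass at least $1/2$. One measure can do this for at most two values of $c$. So $X$ carries continuum many ergodic measures.

Restriction to $C(X)$ is a continuous affine surjection from the traces of $\mathcal A$ onto the invariant probability measures. The preimage of an ergodic measure is a nonempty closed face, so it contains an extreme trace. This proves part 2.

### Failure of comparison

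Let $\beta$ be a complex line bundle on $(\mathbb R/\mathbb Z)^2$ whose first Chern class generates $H^2$. Let $\xi$ be the rank $k$ bundle on $T=((\mathbb R/\mathbb Z)^2)^k$ given by the direct sum of the pullbacks of $\beta$ from the $k$ factors. Represent $\xi$ by a projection over $C(T)$. Let $q$ be its pullback under $x\mapsto x(0,0)$, and use the same letter for its restrictions to subsets of $\Omega$. Since $q$ has constant rank $k$, we have $\tau(q)=k$ for every trace $\tau$ of $\mathcal A$.

Suppose that $[q]-[1]\in K_0(\mathcal A)_+$. The compact invariant sets $Z_n=X\cup\bigcup_{l\ge n}X_l$ decrease to $X$, so
$$\mathcal A=\varinjlim C(Z_n)\rtimes\Lambda.$$
By continuity of ordered $K_0$, the class $[q]-[1]$ is positive for some $C(Z_n)\rtimes\Lambda$. It is then positive for the quotient $C(X_n)\rtimes\Lambda$.

Take $H,Y,s,s'$ as above for this $X_n$. For $x\in Y$, define a covariant representation on $\ell^2(\Lambda/H)$ by
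$$\varphi\,\delta_{gH}=\varphi(gx)\,\delta_{gH}\quad(\varphi\in C(X_n)),\qquad\gamma\,\delta_{gH}=\delta_{\gamma gH}\quad(\gamma\in\Lambda).$$
Together these give a unital \*-homomorphism
$$\Pi:C(X_n)\rtimes\Lambda\to M_s(C(Y)).$$

The projection $\Pi(q)$ defines a bundle of rank $ks$ on $Y=((\mathbb R/\mathbb Z)^2)^{ks'}$. This bundle is the sum of a trivial bundle and the pullbacks of $\beta$ from all $ks'$ factors. By the Whitney and Künneth formulas, its Chern class $c_{ks'}$ is nonzero.

On the other hand, positivity gives $[\Pi(q)]-[1_s]=[\eta]$ for some vector bundle $\eta$ of rank $(k-1)s$. The bundles $\eta$ and $\Pi(q)$ have the same Chern classes. By (5), $c_{ks'}(\eta)=0$. This contradiction shows that $[q]-[1]\notin K_0(\mathcal A)_+$.

On a finite complex of dimension $2k$, every $K^0$-class of rank at least $k$ is the class of a vector bundle [Hu, Ch. 9, Thm. 1.2]. The class $k([\xi]-[1])$ has rank $k(k-1)\ge k$. So $k([q]-[1])$ is positive in $K_0(\mathcal A)$, and it is nonzero because its trace is positive. Hence $K_0(\mathcal A)$ is not weakly unperforated.

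Strict comparison fails, since $\tau(1)<\tau(q)$ for all $\tau$ while $1\not\precsim q$. A simple, unital, exact, $\mathcal Z$-stable C\*-algebra has strict comparison [R]. A simple, separable, unital, infinite-dimensional C\*-algebra of finite nuclear dimension is $\mathcal Z$-stable [W]. This completes the proof of Theorem A. ∎

### Proof of Corollary B

Let $u_g$ be the canonical unitaries of $\mathcal A=C^*(G,\sigma)$. Put $\mathcal B=\mathcal A$, with the action $\alpha_g=\operatorname{Ad}u_g$. Let $\lambda_g$ be the implementing unitaries of $\mathcal B\rtimes G=\mathcal B\rtimes_rG$.

The unitaries $u_g^*\lambda_g$ commute with $\mathcal B$ and form a projective representation with cocycle $\bar\sigma=\sigma$. The universal properties therefore give an isomorphism
$$\mathcal B\rtimes G\cong\mathcal B\otimes\mathcal A,\qquad b\mapsto b\otimes1,\quad\lambda_g\mapsto u_g\otimes u_g.$$
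This algebra is simple, since both factors are simple and nuclear.

For each trace $\tau$ of $\mathcal A$, the map $\mathrm{id}\otimes\tau$ is a conditional expectation onto $\mathcal B$. It is equivariant because $\tau\circ\operatorname{Ad}u_g=\tau$. Distinct traces give distinct expectations. ∎

## 5. Proof of Theorem C

### 5.1. Finitely generated metabelian groups

Let $G$ be finitely generated and metabelian, and put $\mathcal A=C^*(G,\sigma)$. A state invariant under all $\operatorname{Ad}u_g$ is a trace. By amenability, every nonempty compact convex invariant set of states therefore contains a trace. In particular, every proper ideal is annihilated by a trace. The canonical trace is faithful, so uniqueness of the trace implies simplicity. This direction is well known.

Conversely, suppose that $\mathcal A$ is simple, and let $\phi$ be a trace.

**Claim.** *Let $H$ be a normal subgroup with $\phi(u_h)=0$ for all $h\in H\setminus\{1\}$. If $g\neq1$ is central modulo $H$, then $\phi(u_g)=0$.*

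Suppose first that $g$ has infinitely many distinct conjugates $\gamma_ig\gamma_i^{-1}$. They are congruent modulo $H$, so the unitaries $u_{\gamma_i}u_gu_{\gamma_i}^*$ are orthonormal in $L^2(\phi)$. Each has trace $\phi(u_g)$. Bessel's inequality gives $\phi(u_g)=0$.

Suppose next that $g$ has finitely many conjugates and that $\phi(u_g)\neq0$. If $\gamma$ centralizes $g$, then $u_\gamma u_gu_\gamma^*$ is a scalar multiple of $u_g$, and applying $\phi$ shows that the scalar is $1$. So the conjugates of $u_g$ correspond bijectively to those of $g$. Their sum is a non-scalar central element, which contradicts simplicity. This proves the claim.

Put $A=[G,G]$ and
$$A_0=\{a\in A:u_au_b=u_bu_a\text{ for all }b\in A\}.$$
Then $A_0$ is normal in $G$. The trace property gives $\phi(u_a)=0$ for $a\in A\setminus A_0$.

Conjugation makes the abelian group $\widetilde A_0=\{\zeta u_a:\zeta\in\mathbb T,\ a\in A_0\}$ a module over the commutative Noetherian ring $\mathbb Z[G/A]$. The module $A$ is finitely generated, hence so is $A_0$. Choose a finitely generated submodule $B\subset\widetilde A_0$ that maps onto $A_0$.

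Let $I$ be the augmentation ideal. It annihilates $B\cap\mathbb T$. By the Artin–Rees lemma, for large $n$ the submodule $D=I^nB$ satisfies $D\cap\mathbb T=\{1\}$.

The faithful canonical trace vanishes on $D\setminus\{1\}$, so $D$ generates a copy of its group C\*-algebra inside $\mathcal A$. The states of $\mathcal A$ extending the trivial character of $D$ form a nonempty compact convex invariant set. So some trace takes the value $1$ on $D$. This trace is faithful by simplicity, which forces $D=\{1\}$. Hence $I^nA_0$ is trivial.

Apply the claim successively along $I^nA_0\subset I^{n-1}A_0\subset\dots\subset A_0$. We get $\phi(u_a)=0$ for all $a\in A_0\setminus\{1\}$, and so for all $a\in A\setminus\{1\}$. A final application with $H=A$ shows that $\phi$ is the canonical trace. ∎

### 5.2. A locally finite metabelian example

We construct finite affine spaces $X_n$ over $\mathbb F_2$, for $n\ge3$, with affine actions of finite elementary abelian 2-groups $\Lambda_n$. Start with $X_3=\mathbb F_2$ and $\Lambda_3$ trivial.

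Given $X_n$, identify it with $\mathbb F_2^m$. Choose $d$ with $(2^m+m)2^{1-d}\le2^{-n}$. Let $V=\mathbb F_2^{md}$, and split its coordinates into $m$ blocks of size $d$. Let $\mu_i$ be the product of the coordinates in block $i$, and put $\mu=(\mu_1,\dots,\mu_m):V\to\mathbb F_2^m$.

Let $\mathcal U$ be the set of sums of an odd number of linear parts of elements of $\Lambda_n$. These linear parts commute and square to $1$, so $A^2=1$ for each $A\in\mathcal U$. Define
$$X_{n+1}=\{A\mu+f:\ A\in\mathcal U,\ f:V\to\mathbb F_2^m\text{ polynomial of degree}<d\}.$$
This is an affine space of functions $V\to X_n$. The group $\Lambda_{n+1}=\Lambda_n\times V$ acts on it affinely, by postcomposition and by translation of the argument. Evaluation at $0$ is a $\Lambda_n$-equivariant affine surjection $X_{n+1}\to X_n$.

**(i)** *Every $x\in X_{n+1}$ is a surjection $V\to X_n$.*

We use a degree argument of Chevalley–Warning type. The equation $x(v)=c$ is equivalent to a system $\mu_i(v)+f_i(v)=0$, $1\le i\le m$, with $\deg f_i<d$. The indicator function of its solution set is $\prod_i(1+\mu_i+f_i)$. This is the product of all $md$ variables plus terms of lower degree, so it is not the zero function.

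**(ii)** *Every $\Lambda_n$-invariant probability measure $\nu$ on $X_n$ is within $2^{-n}$, in $\ell^1$-norm, of the image of the uniform measure on some $\Lambda_{n+1}$-orbit.*

Choose $f:V\to X_n$ depending on only $d-1$ coordinates, whose distribution is within $2^{m+1-d}$ of $\nu$. Then $\deg f<d$. The point $x=\mu+f\in X_{n+1}$ differs from $f$ on a proportion at most $m2^{-d}$ of $V$. So its distribution is within $2^{-n}$ of $\nu$. The image of the uniform measure on the orbit of $x$ is the $\Lambda_n$-average of this distribution. This proves (ii).

Put $X=\varprojlim X_n$. By (i), the abelian group $\bigcup_n\Lambda_n$ acts minimally on $X$. For a minimal action of an abelian group, every stabilizer equals the kernel of the action. So the quotient $\Lambda$ by this kernel acts freely and minimally. Hence $C(X)\rtimes\Lambda$ is simple, and its trace simplex is the simplex of invariant probability measures on $X$.

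Let $L$ be the dual of the $\mathbb F_2$-vector space of continuous affine functions $X\to\mathbb F_2$. Evaluation identifies $X$ with the set of functionals that take the value $1$ on the constant function $1$. By Lemma 2.1, $C(X)\rtimes\Lambda\cong C^*(G,\sigma)$, where $G$ is a semidirect product of two countable elementary abelian 2-groups. This group is locally finite and metabelian, so the algebra is AF.

It remains to identify the simplex. Start with any invariant probability measure $\nu_n$ on $X_n$. Apply (ii) repeatedly to get uniform orbit measures $\nu_j$ on $X_j$, for $j>n$, such that the image of $\nu_{j+1}$ is within $2^{-j}$ of $\nu_j$. Their images in each fixed $X_j$ converge. The limits define an invariant measure $\rho$ on $X$ whose marginals satisfy
$$\|\rho_j-\nu_j\|_1\le2^{1-j}\qquad(j\ge n).$$

The measure $\rho$ is ergodic. Indeed, suppose $\rho=\frac12(\alpha+\alpha')$ with $\alpha,\alpha'$ invariant probability measures. For $j>n$, the marginal $\alpha_j$ is constant on the orbit supporting $\nu_j$ and has mass at most $2^{2-j}$ outside it. So $\|\alpha_j-\rho_j\|_1\to0$. These norms are nondecreasing in $j$, so $\alpha=\rho$.

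Since $n$ and $\nu_n$ were arbitrary, the ergodic measures are dense. The choices $\nu_3=\delta_0$ and $\nu_3=\delta_1$ give different measures. A metrizable Choquet simplex with more than one point and dense extreme boundary is the Poulsen simplex [LOS]. ∎

## 6. Proof of Theorem D

We iterate the finite-quotient construction of Higson, Lafforgue and Skandalis [HLS].

Let $\Gamma_0$ be the free group of rank two. Suppose that $\Gamma_m=\Gamma_0*Q_0*\dots*Q_{m-1}$ has been defined, with each $Q_l$ finite. Fix an enumeration of its nonidentity elements. Since $\Gamma_m$ is residually finite, there is a finite quotient $\theta_m:\Gamma_m\to Q_m$ such that:

* $\theta_m$ is injective on each of $Q_0,\dots,Q_{m-1}$;
* for each $n\le m$, $\theta_m$ kills none of the first $m+1$ nonidentity elements of $\Gamma_n$.

Put $\Gamma_{m+1}=\Gamma_m*Q_m$. Let $\varphi_{m,0}:\Gamma_m\to\Gamma_{m+1}$ be the inclusion. Let $\varphi_{m,1}$ be $\theta_m$ followed by the inclusion of $Q_m$.

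For $x=(x_m)_{m\ge0}\in\{0,1\}^{\mathbb N}$, put $H_x=\varinjlim(\Gamma_m,\varphi_{m,x_m})$. If $x$ and $y$ eventually agree, then $H_x=H_y$ canonically. Define
$$\mathcal G=\{(x,h,y):x\text{ and }y\text{ eventually agree},\ h\in H_x\},$$
with product $(x,h,y)(y,h',z)=(x,hh',z)$.

For binary words $u,v$ of length $n$ and $g\in\Gamma_n$, put
$$Z(u,g,v)=\{(uz,[g],vz):z\in\{0,1\}^{\mathbb N}\}.$$
This set is the disjoint union of the two sets $Z(ui,\varphi_{n,i}(g),vi)$, $i=0,1$. Also $Z(u,g,v)Z(v,g',w)=Z(u,gg',w)$. Since equality in a direct limit holds at a finite stage, these sets form a countable basis of compact open bisections for an étale topology. The groupoid is minimal. Its isotropy is the union of the sets $Z(u,g,u)$, so it is open.

To see that $\mathcal G$ is Hausdorff, we show that its unit space is closed. It suffices to show that, for $1\neq g\in\Gamma_n$, the set $\{x:[g]=1\text{ in }H_x\}$ is closed.

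If $x_m=0$ for all $m\ge n$, then $[g]\ne1$. Otherwise let $m\ge n$ be the first index with $x_m=1$. Every later connecting map sends each finite free factor injectively into a finite free factor. So $[g]=1$ if and only if $\theta_m(g)=1$. This holds for only finitely many $m$, so the set is clopen.

At $x=000\ldots$, the isotropy group is $\Gamma_0*Q_0*Q_1*\cdots$, which is C\*-simple by Paschke–Salinas [PS]. At $x=111\ldots$, it is the increasing union of the groups $Q_m$, which is nontrivial and amenable.

By [CN, Cor. 7.9], if $C^*_r(\mathcal G)$ is simple and one interior isotropy group is amenable, then all interior isotropy groups are trivial. Hence $C^*_r(\mathcal G)$ is not simple. ∎
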